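# The Cheeger–Goresky–MacPherson conjecture and the $L^2$ Stokes theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $L^2$ cohomology of the regular part of any complex projective variety, with its incomplete Fubini–Study metric, is the intersection cohomology of the variety. We also prove the $L^2$ Stokes theorem, discreteness of the spectrum of the Laplacian in all degrees, and the Hodge decomposition and hard Lefschetz theorems for $L^2$ harmonic forms. The results hold on compact Kähler spaces with arbitrary singularities, with coefficients in any polarized complex variation of Hodge structure.

## 1. Introduction

Let $X$ be a reduced complex space of pure dimension $n$. Let $Z\supset X_{\rm sing}$ be a nowhere dense closed analytic subset, and put $M=X\setminus Z$.

An *ambient metric* is a Hermitian metric on $M$ which, near each point of $X$, is mutually bounded with the metric induced by a local embedding in $\mathbb C^N$. A *Kähler metric on $X$* is locally the restriction of a Kähler metric on an open subset of $\mathbb C^N$. The Fubini–Study metric of a projective variety is an example of both.

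Let $E$ be a polarized complex variation of Hodge structure (VHS) on $M$, with its Hodge metric, flat connection $d$ and Higgs field $\theta$. Nothing is assumed about its monodromy. The main case is $E=\mathbb C$, $M=X_{\rm reg}$.

For $U\subset X$ open, let $\mathcal L^k(U,E)$ be the space of measurable $E$-valued $k$-forms $u$ on $U\cap M$ such that $u$ and $du$ are $L^2$ on $K\cap M$ for every compact $K\subset U$. Norms are taken with an ambient metric, and derivatives are distributional derivatives on $M$. This defines a complex $\mathcal L^\bullet(E)$ of fine sheaves on $X$. We normalize the intersection complex $IC_X(E)$ to be the local system of $E$ in degree $0$ on $M$.

**Theorem A.** *The de Rham isomorphism on $M$ extends to an isomorphism $\mathcal L^\bullet(E)\simeq IC_X(E)$ in the derived category of $X$.*

Write $\delta$ for the formal adjoint of $d$. Let $d_{\min}$ be the $L^2$ closure of $d$ on $C_c^\infty(M)$, and let $d_{\max}$ have domain $\{u\in L^2: du\in L^2\}$. The cohomology of $d_{\max}$ is the $L^2$ cohomology $H^*_{(2)}$.

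**Theorem B.** *Let $X$ be compact, with an ambient metric.*

1. *$H^k_{(2)}(M,E)\cong IH^k(X,E)$ for all $k$.*
2. *$d_{\min}=d_{\max}$ in all degrees.*
3. *The Laplacian $\Delta$ of this complex has compact resolvent. Its kernel in degree $k$ is $\mathcal H^k=\{u\in L^2: du=\delta u=0\}\cong IH^k(X,E)$.*

**Theorem C.** *Let $X$ be compact with a Kähler metric $\omega$. Then the self-adjoint operator $\Delta$ commutes with $L=\omega\wedge$, with its adjoint $\Lambda$, and with the projections onto Hodge types. Hence $\mathcal H^k$ has a Hodge decomposition, $L^j:\mathcal H^{n-j}\to\mathcal H^{n+j}$ is an isomorphism, and the Hodge–Riemann relations hold.*

For projective $X$ and $E=\mathbb C$, Theorems B(1) and C were conjectured by Cheeger, Goresky and MacPherson [CGM]. Theorem B(2) is the $L^2$ Stokes conjecture, stated explicitly in [GL].

### Previous results

For ambient metrics and constant coefficients, the following was known.

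- The isomorphism B(1) holds for conical singularities [Ch, CGM] and for surfaces [HP, Na]. Ohsawa [O1] proved it for isolated singularities, using work of Saper [Sa]. Pardon and Stern [PS] developed the Hodge theory in the isolated case.
- The Stokes theorem holds for curves and conical singularities [Ch, BL], and in degree $0$ in general [LT]. For isolated singularities, Grieser and Lesch [GL] proved it in degrees other than $n-1,n$. They proved discreteness in degrees other than $n,n\pm1$.

The general case of B(1) was claimed in [O2], but is recorded as open in [SZ]. The preprint arXiv:2508.17833 also proposes a proof. I know of no accepted proof, and neither argument is used here.

With coefficients, $L^2$ resolutions were known for suitable *complete* metrics. For normal crossing boundaries see [Zu, CKS, KK, Moc]. On arbitrary complex spaces, Shentu and Zhao [SZ] used a non-canonical complete metric. Deng and Hao [DH] resolved the Dolbeault complex of a tame harmonic bundle by perturbing both the Kähler metric and the harmonic metric. Here neither metric is perturbed.

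### Method

We argue by induction on $n$, with three ingredients.

1. A Lipschitz vector field shows that, away from a given point, $X$ is locally a product of a disc and a space of dimension $n-1$ (§3). The relevance of Lipschitz stratifications to the problem is noted in [SZ].
2. The Stokes theorem by itself implies the Kähler identities on the natural operator domains (§4). We approximate by complete metrics, as in [De, O1], and show that the resolvents converge.
3. A weighted Hardy inequality holds in every degree $k\le n-1$ (§5). It comes from the Bochner method for Higgs operators [Si, DH], applied to $\bar\partial+\partial f\wedge$ with $f=-a\log|z|$, together with the finite length of the Hodge decomposition. It extends estimates of the kind found in [DF, Gr, PS] to a full range of weights in the critical degree $n-1$.

The second and third ingredients are the main new points. We do not compare the Hodge structure of Theorem C with Saito's.

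Some hypothesis on $E$ is necessary. The trivial flat line bundle on the punctured disc with metric $|z|^{-2c}$, $0<c<1$, is a tame harmonic bundle. The Stokes theorem fails for it, as one sees by pairing a cut-off of $1$ with $d\arg z$.

## 2. Three local properties

All integrals are over $M$, but supports and compact sets are taken in $X$. A form is $L^2_{\rm loc}$ on $U\subset X$ if it is $L^2$ on $K\cap M$ for every compact $K\subset U$.

The dual $E^\vee$ is again a polarized VHS. The conjugate-linear Hodge star $*$ maps $E$-valued forms isometrically to $E^\vee$-valued forms, and $\delta=\pm *^{-1}d\,*$.

A sequence $u_j\in\mathcal L^k(U,E)$ is *weakly null* if $u_j$ and $du_j$ tend weakly to $0$ in $L^2$ on each compact subset of $U$. Consider the following properties of an open set $U\subset X$.

**(S)** If $u\in\mathcal L^k(U,E)$, $v\in\mathcal L^{2n-1-k}(U,E^\vee)$, and one of them has compact support, then
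$$B(u,v):=\int du\wedge v+(-1)^ku\wedge dv=0 .$$

**(I)** Theorem A holds on $U$.

**(C)** If $u_j\in\mathcal L^k(U,E)$ and $v_j\in\mathcal L^{2n-k}(U,E^\vee)$ are weakly null and supported in a fixed compact set, then $\int u_j\wedge v_j\to0$.

Property (C) is the div-curl lemma of Murat and Tartar in this setting. Properties (S) and (C) are local, by partitions of unity. Property (I) is local because $IC_X(E)$ is characterized by local axioms relative to a Whitney stratification [GM, §3].

**Theorem 2.1.** *Properties (S), (I) and (C) hold on $X$.*

The definitions of $\mathcal L^\bullet$, (S) and (C) make sense more generally. Let $V$ be a locally closed subset of a Euclidean space. Suppose that a dense open subset $V^\circ$ is an oriented submanifold carrying a flat bundle with a metric, and replace $2n$ by $\dim_{\mathbb R}V^\circ$.

These notions are invariant under bi-Lipschitz homeomorphisms of pairs $(V,V^\circ)$ covered by flat isomorphisms of bounded distortion. Indeed, bi-Lipschitz pull-back preserves $L^2$ forms and commutes with $d$ on them [Te].

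Let $I$ be an open interval and $\pi:V\times I\to V$ the projection. Pull back the bundle and its metric. Fix $\sigma\in C_c^\infty(I)$ with $\int\sigma=1$. For $u=u_0(t)+dt\wedge u_1(t)$, put
$$Pu=\int\sigma(s)u_0(s)\,ds,\qquad (Ku)(t)=\int\sigma(s)\int_s^tu_1(\tau)\,d\tau\,ds .$$

**Lemma 2.2.** *On $\mathcal L^\bullet(V\times I)$ we have $dP=Pd$ and*
$$u=\pi^*Pu+K\,du+d\,Ku. \tag{2.1}$$
*In particular, $\pi^{-1}\mathcal L^\bullet_V\to\mathcal L^\bullet_{V\times I}$ is a quasi-isomorphism. If (S) and (C) hold on $V$, they hold on $V\times I$.*

*Proof.* Let $S_\varepsilon$ be mollification in $t$. It commutes with $d=d_V+dt\wedge\partial_t$. Hence the two coefficients of $S_\varepsilon u$ are smooth functions of $t$ with values in $\mathcal L^\bullet(V)$.

For such forms, $dP=Pd$ and (2.1) follow from the fundamental theorem of calculus. Property (S) follows from that theorem, Fubini's theorem and (S) on $V$. Letting $\varepsilon\to0$ gives the general case.

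For (C), write $1-S_\varepsilon=dK_\varepsilon+K_\varepsilon d$ on compactly supported forms. Here $K_\varepsilon u$ is the convolution of $u_1$ with a kernel of $L^1$ norm $O(\varepsilon)$. By (S), replacing $u_j,v_j$ by $S_\varepsilon u_j,S_\varepsilon v_j$ changes $\int u_j\wedge v_j$ by $O(\varepsilon)$, uniformly in $j$.

For fixed $\varepsilon$ and $t$, the coefficients of the mollified forms are weakly null on $V$, with bounds uniform in $t$. Now apply (C) on $V$ and dominated convergence. ∎

## 3. A Lipschitz radial vector field

We use the following theorem of Mostowski [Mos] and Parusiński. See [P2, §1] or [NV] for existence, and [P1, Proposition 1.5] for the extension property.

**Lipschitz stratification theorem.** *Let $\Sigma\subset\mathbb R^m$ be compact and subanalytic, and let a finite family of compact subanalytic subsets be given, one of them a point. Then $\Sigma$ has a finite stratification by subanalytic manifolds, compatible with the family, whose closed skeleta $\Sigma^0\subset\Sigma^1\subset\cdots$ have the following property for some constant $C$.*

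*If $\Sigma^{j-1}\subset A\subset\Sigma^j$, every $\ell$-Lipschitz stratified vector field on $A$ vanishing on $\Sigma^0$ extends to a $C\ell$-Lipschitz stratified vector field on $\Sigma^j$.*

Here "stratified" means tangent to the strata, and "compatible" means that each set of the family is a union of strata.

**Lemma 3.1.** *Take such a stratification of a closed ball $\Sigma$ centred at $0\in\Sigma^0$. Near $0$ there is a Lipschitz stratified vector field $\xi$ with*
$$|\xi(z)-z|\le |z|/2. \tag{3.1}$$

*Proof.* We prove the following claim by induction on $j$. For each $\eta\in(0,1)$ there is $\ell$ such that, for every $x\in\Sigma^j\setminus\{0\}$ close enough to $0$, some $\ell$-Lipschitz stratified field $v$ on $\Sigma$ satisfies $|v(x)-x|\le\eta|x|$.

For $j=0$ the claim is vacuous. Let $\ell'$ be the constant for $j-1$ and $\eta/4$, and put $\kappa=\eta/(2\ell'+2)$.

Suppose some $y\in\Sigma^{j-1}$ has $|x-y|\le\kappa|x|$. The field chosen for $y$ then satisfies
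$$|v(x)-x|\le(\ell'+1)\kappa|x|+\eta|y|/4\le\eta|x|.$$

Otherwise, put $v=0$ on $\Sigma^{j-1}$, and let $v(x)$ be the orthogonal projection of $x$ onto the tangent space of its stratum. This field is $\kappa^{-1}$-Lipschitz, so it extends to $\Sigma$ with a Lipschitz constant independent of $x$. By curve selection, the angle between $x$ and the tangent space of its stratum tends to $0$ as $x\to0$. This proves the claim.

Apply the claim to the top skeleton with $\eta=1/8$. There is a fixed $c>0$ such that the field chosen for $x$ satisfies (3.1) on $\{|z-x|\le c|x|\}$. Glue these fields by a partition of unity subordinate to such balls, with bounded overlap and gradients $O(1/|z|)$. On its ball each field is $O(|z|)$, so the glued field is Lipschitz. It is stratified and satisfies (3.1). ∎

Now fix a point $0\in Z$ and a local embedding $X\subset\mathbb C^N$. Write
$$r=|z|,\qquad U_\rho=X\cap\{r<\rho\},\qquad Y_\rho=U_\rho\setminus\{0\}.$$
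Fix a complex Whitney stratification of $X$ in which $Z$ and $\{0\}$ are unions of strata.

**Proposition 3.2.** *Near $0\in\mathbb C^N$ there is a Lipschitz vector field $\xi$ which satisfies (3.1), is tangent to the Whitney strata, and has $|\theta(\xi)|$ bounded on $M$.*

*Proof.* We first show that on each irreducible component of the germ $(X,0)$ there are finitely many nonzero holomorphic germs $h_i$ such that
$$|\theta(v)|\le C\sum_i|dh_i(v)/h_i| \tag{3.2}$$
for all tangent vectors $v$ over a dense open subset of the component.

Take a projective resolution of the component on which the preimage of $Z$ is a simple normal crossing divisor. Let $p$ be a point over $0$. After a relatively ample twist, the ideals of $p$ and of the components of the divisor are generated by sections over a neighbourhood of the fibre. So there are coordinates $y_1,\dots,y_n$ at $p$ which are meromorphic functions on the germ downstairs, with the divisor contained in $\{y_1\cdots y_n=0\}$ near $p$.

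By the Schwarz lemma for period maps [Si, §10], a polarized VHS on the unit disc has $|\theta|\le C$ at the centre, with $C$ depending only on the rank. Applying this to coordinate discs of radius $|y_j|$ gives $|\theta(v)|\le C\sum|dy_j(v)/y_j|$ near $p$. Cover the compact fibre by finitely many such neighbourhoods, and write each $y_j$ as a quotient of holomorphic germs. This proves (3.2).

Extend all the $h_i$ to germs on $\mathbb C^N$. Apply Lemma 3.1 in $\mathbb C^N\times\mathbb C$, with a stratification compatible with $\mathbb C^N\times0$, with the closures of the Whitney strata in it, and with the graphs of the $h_i$. Call the resulting field $(\xi',\xi'')$ and put $\xi(z)=\xi'(z,0)$. Tangency gives
$$\xi''(z,0)=0,\qquad dh_i\big(\xi'(z,h_i(z))\big)=\xi''(z,h_i(z))$$
whenever $h_i(0)=0$. Since the field is Lipschitz, $|dh_i(\xi(z))|\le C|h_i(z)|$. This bound is trivial if $h_i(0)\ne0$. By (3.2) and continuity, $\theta(\xi)$ is bounded on $M$. ∎

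Fix $R\le1$ such that $\xi$ is defined on a neighbourhood of $\{r\le R\}$.

**Proposition 3.3.**

(a) *Each $x\in Y_R$ has a neighbourhood in $X$ which is bi-Lipschitz equivalent to $X'\times I^2$, where $X'$ is a complex space of pure dimension $n-1$. The equivalence respects Whitney strata and $M$. It identifies $E$, with bounded distortion of the metric, with the flat pull-back of a polarized VHS.*

(b) *There is a homeomorphism $\Psi:(X\cap\{r=R\})\times(0,\infty)\to Y_R$ respecting $M$, with $r\circ\Psi=Re^{-t}$. On $\{t\le T\}$, its bi-Lipschitz constant and the distortion of parallel transport along the $t$-lines are at most $Ce^{CT}$.*

*Proof.* The flow of a Lipschitz field tangent to the strata preserves them. Indeed, by uniqueness of integral curves, the set of times that a curve spends in a given stratum, or outside $X$, is open. Along the flow of $\xi$, the logarithm of the norm of a flat section changes at rate at most $2|\theta(\xi)|$. Both remarks also apply to $i\xi$, because the strata are complex and $\theta$ is complex linear.

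(a) Let $H$ be a complex affine hyperplane through $x$ transverse to $\xi(x)\neq0$. Near $x$ it is transverse to every stratum. Put
$$G(y,s,t)=\Phi^{\xi}_s\Phi^{i\xi}_t(y)\qquad(y\in H),$$
where $\Phi$ denotes the flow.

The Lipschitz constant of $G(y,s,t)-y-(s+it)\xi(x)$ tends to $0$ on shrinking neighbourhoods of $(x,0,0)$. Hence $G$ is a local bi-Lipschitz homeomorphism onto a neighbourhood of $x$ in $\mathbb C^N$. Take $X'=X\cap H$ near $x$, with the VHS $E|_{M\cap H}$. The manifold $M\cap H$ is dense in $X'$ by the product structure.

(b) Use the flow of $-r^2\xi/\operatorname{Re}\langle\xi,z\rangle$. By (3.1) this field is Lipschitz, is a bounded multiple of $\xi$, and decreases $\log r$ at unit speed. The bounds follow from Gronwall's inequality. ∎

## 4. The Stokes theorem implies the Kähler identities

Give $E$-valued forms their *total* Hodge type, the sum of the type of the form and the type in $E$. Write $d=\partial+\bar\partial$ for the components of total type $(1,0)$ and $(0,1)$. Thus $\bar\partial=\bar\partial_E+\theta$ and $\partial=\partial_E+\theta^*$.

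For any Kähler metric on $M$ we have Deligne's identities [Zu, §2]
$$\partial^*=i[\Lambda,\bar\partial],\qquad\bar\partial^*=-i[\Lambda,\partial]. \tag{4.1}$$
Stars on differential operators denote formal adjoints. On smooth forms, $d\delta+\delta d$ therefore commutes with $L$, $\Lambda$ and the type projections. For an incomplete metric the difficulty lies in the operator domains.

In this section, $U\subset X$ is an open set **on which (S) holds**, and $\omega$ is a Kähler metric on the complex space $U$. Let $W(U)$ be the space of forms $u$ such that $u$, $du$ and $\delta u$ are $L^2_{\rm loc}$ on $U$. Let $W_c(U)$ be the subspace of forms with compact support in $U$. By (S),
$$\langle du,v\rangle=\langle u,\delta v\rangle\qquad(u\in\mathcal L^\bullet(U,E),\ v\in W_c(U)). \tag{4.2}$$

**Proposition 4.1.** *The operators $L$, $\Lambda$ and the type projections preserve $W(U)$.*

*Proof.* The statement is local. Work in a small ambient ball $\mathbb B$, scaled to have radius one.

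Put $\omega_0=\omega+i\partial\bar\partial\gamma(|z|^2)$. Here $\gamma$ is smooth, convex and nondecreasing, vanishes on $[0,1/4]$, and equals $-\log(1-s)$ plus a constant near $s=1$. Then $\omega_0=\omega$ on the half ball, and $\omega_0$ is complete on $\mathbb B$. So there are cut-off functions $\chi_j\in C_c^\infty(\mathbb B)$ tending to $1$ with $\sup|d\chi_j|_{\omega_0}\to0$.

These cut-offs and (S) give $d_{\min}=d_{\max}$ on $(M\cap\mathbb B,\omega_0)$. Call this operator $T$. Then $T^*=\delta_{\min}=\delta_{\max}$, so **$C_c^\infty(M\cap\mathbb B)$ is a core for both $T$ and $T^*$.**

Define $Z\cap\mathbb B$ by holomorphic functions $g_i$ with $\sum|g_i|^2<e^{-1}$, and put $\psi=-\log(-\log\sum|g_i|^2)$. Then $i\partial\bar\partial\psi\ge i\partial\psi\wedge\bar\partial\psi$, and $\psi\to-\infty$ along $Z$. Thus
$$\omega_\varepsilon=\omega_0+\varepsilon\, i\partial\bar\partial\psi$$
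is a complete Kähler metric on $M\cap\mathbb B$ for every $\varepsilon>0$.

The positive square root of the endomorphism comparing $\omega_\varepsilon$ with $\omega_0$ gives a complex linear isometry of tangent bundles. Combined with the square root of the volume ratio, it identifies $L^2(\omega_\varepsilon)$ unitarily with $L^2(\omega_0)$. This identification intertwines the operators $L$, $\Lambda$ and the type projections of the two metrics. It is given by bundle maps which tend to the identity in $C^\infty_{\rm loc}(M\cap\mathbb B)$.

Let $T_\varepsilon$ be the operator on $L^2(\omega_0)$ corresponding to the closure of $d$ for $\omega_\varepsilon$, and let $\Delta_\varepsilon$ be its Laplacian. By completeness, $\Delta_\varepsilon$ is essentially self-adjoint on $C_c^\infty$ [Cf]. Hence $(1+\Delta_\varepsilon)^{-1}$ commutes with $L$, $\Lambda$ and the type projections.

For $\varphi\in C_c^\infty$ we have $T_\varepsilon\varphi\to T\varphi$ and $T_\varepsilon^*\varphi\to T^*\varphi$. Let $\Pi_\varepsilon$ and $\Pi$ be the orthogonal projections onto the graphs of $T_\varepsilon$ and $T$. It follows that
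$$\Pi_\varepsilon(\varphi,T\varphi)\to(\varphi,T\varphi),\qquad\Pi_\varepsilon(-T^*\varphi,\varphi)\to0 .$$
By the core property, these vectors are dense in the graph of $T$ and in its orthogonal complement, respectively. So $\Pi_\varepsilon\to\Pi$ strongly.

The diagonal entries of $\Pi$ are $(1+T^*T)^{-1}$ and $1-(1+TT^*)^{-1}$. Since $T^2=0$, their difference is $(1+\Delta_0)^{-1}$, where $\Delta_0=T^*T+TT^*$. The same holds for $T_\varepsilon$. Therefore
$$(1+\Delta_\varepsilon)^{-1}\to(1+\Delta_0)^{-1}\quad\text{strongly}.$$

Thus $L$, $\Lambda$ and the type projections commute with $(1+\Delta_0)^{-1}$, and hence with its square root. They therefore preserve the range of the square root, which is $\operatorname{Dom}T\cap\operatorname{Dom}T^*$. Apply this to cut-offs of elements of $W(U)$ supported in the half ball. ∎

It follows that $\partial,\bar\partial,\partial^*,\bar\partial^*$ all map $W_c(U)$ into $L^2$.

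Put $Q(u,v)=\langle du,dv\rangle+\langle\delta u,\delta v\rangle$ and $Q(v)=Q(v,v)$. Let $f$ be a real function on $U$ which is locally the restriction of a smooth ambient function. Define
$$D'=\partial+\bar\partial f\wedge,\qquad D''=\bar\partial+\partial f\wedge,\qquad\Theta_f(v)=\langle[i\partial\bar\partial f,\Lambda]v,v\rangle .$$
From (4.1) and its commutators with $f$ we get the following identities on distributions:
$$D'^*=i[\Lambda,D''],\quad D''^*=-i[\Lambda,D'],\quad D'=-i[D''^*,L],\quad D''=i[D'^*,L]. \tag{4.3}$$

**Lemma 4.2.** *For $u,v\in W_c(U)$,*
$$\langle D''v,D'v\rangle+\langle D'^*v,D''^*v\rangle=\Theta_f(v), \tag{4.4}$$
$$\|\partial v\|^2+\|\partial^*v\|^2=\|\bar\partial v\|^2+\|\bar\partial^*v\|^2=\tfrac12Q(v), \tag{4.5}$$
$$Q(Lu,v)=Q(u,\Lambda v). \tag{4.6}$$

*Proof.* By (4.2), $\langle du,\delta v\rangle=0$. Proposition 4.1 allows us to separate types, which gives
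$$\langle\bar\partial u,\bar\partial^*v\rangle=0,\qquad\langle\partial u,\bar\partial^*v\rangle+\langle\bar\partial u,\partial^*v\rangle=0 . \tag{4.7}$$

Each type component of $\partial f\wedge u$ lies in $\mathcal L^\bullet(U,E)$. So (4.2) also gives $\langle\partial f\wedge u,\bar\partial^*v\rangle=\langle\bar\partial(\partial f\wedge u),v\rangle$. Hence
$$\langle D''u,D''^*v\rangle=\langle\bar\partial\partial f\wedge u,v\rangle .$$

Substitute $D'=-i[D''^*,L]$ and $D'^*=i[\Lambda,D'']$ into the left side of (4.4). Two terms cancel, leaving
$$i\langle D''v,D''^*Lv\rangle-i\langle D''\Lambda v,D''^*v\rangle=i\langle[\Lambda,\bar\partial\partial f]v,v\rangle=\Theta_f(v).$$
Here we used $Lv,\Lambda v\in W_c(U)$. This proves (4.4).

Similarly, (4.3) with $f=0$ gives
$$\|\partial v\|^2-\|\bar\partial^*v\|^2=i\langle\partial v,\bar\partial^*Lv\rangle-i\langle\partial\Lambda v,\bar\partial^*v\rangle,$$
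$$\|\bar\partial v\|^2-\|\partial^*v\|^2=-i\langle\bar\partial v,\partial^*Lv\rangle+i\langle\bar\partial\Lambda v,\partial^*v\rangle .$$
The right sides agree by (4.7). Together with (4.4) for $f=0$, this proves (4.5).

Finally, polarizing (4.5) and using (4.3) gives
$$Q(Lu,v)-Q(u,\Lambda v)=2i\big(\langle\partial u,\bar\partial^*v\rangle+\langle\bar\partial u,\partial^*v\rangle\big)=0.\qquad∎$$

## 5. The Hardy inequality

In this section we assume that (S) holds on the *punctured* neighbourhood $Y_R$. We use the Euclidean metric $\omega=\frac i2\partial\bar\partial r^2$, for which $|dr|\le1$.

For a scalar one-form $\alpha$, let $\iota_\alpha$ be the adjoint of $\alpha\wedge$. Put
$$\delta_b=r^{-2b}\,\delta\, r^{2b}=\delta-2b\,r^{-1}\iota_{dr}.$$

**Proposition 5.1.** *Let $k\le n-1$, $b\ge0$, $a>0$ and $b\le a\le b+1$. Every $k$-form $u\in W_c(Y_R)$ satisfies*
$$a\|r^{a-1}u\|\le C_b\big(\|r^adu\|+\|r^a\delta_bu\|\big), \tag{5.1}$$
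*where $C_b$ is independent of $a$ and $u$.*

*Proof.* Constants implicit in $\lesssim$ depend only on $n$, $b$ and the Hodge types of $E$. Put
$$f=-a\log r,\qquad v=r^au,\qquad D=D''+D',\qquad D^c=D''-D',$$
$$s=a-b,\qquad F=\|r^adu\|+\|r^a\delta_bu\|,\qquad J=s\|r^{-1}\iota_{dr}v\| .$$
Note that $s^2\le s\le a$. Since $D=d+df\wedge$, we have
$$Dv=r^adu,\qquad D^*v=r^a\delta_bu-2s\,r^{-1}\iota_{dr}v. \tag{5.2}$$
By (4.4),
$$\|Dv\|^2+\|D^*v\|^2=\|D^cv\|^2+\|D^{c*}v\|^2+4\Theta_f(v). \tag{5.3}$$

To compute $\Theta_f$, use $i\partial\bar\partial\log r=r^{-2}(\omega-2i\partial r\wedge\bar\partial r)$ and $[L,\Lambda]=k-n$. For a $(1,0)$-form $\alpha$ we also have the pointwise identity
$$\langle[i\alpha\wedge\bar\alpha,\Lambda]v,v\rangle=|\iota_\alpha v|^2+|\iota_{\bar\alpha}v|^2-|\alpha|^2|v|^2 .$$
These give
$$\Theta_f(v)=a\int r^{-2}\Big((n-k-|dr|^2)|v|^2+2|\iota_{\partial r}v|^2+2|\iota_{\bar\partial r}v|^2\Big). \tag{5.4}$$
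All terms are nonnegative, and $\Theta_f(v)\ge a(n-k-1)\|v/r\|^2+J^2$.

**Step 1: $J\lesssim F$.** By (5.2), the left side of (5.3) is at most $F^2+4FJ+4J^2$. Hence
$$\|D^cv\|^2+\|D^{c*}v\|^2+4a(n-k-1)\|v/r\|^2\le F^2+4FJ. \tag{5.5}$$
If $k\le n-2$, the left side is at least $4J^2$. So in that case $J\lesssim F$ and $\|D^cv\|\lesssim F$.

Now let $k=n-1$. By (4.3),
$$[\Lambda,D]=iD^{c*},\qquad[\Lambda,D^c]=-iD^*.$$
Also $\Lambda$ commutes with $\delta_b$. Thus the quantity $F$ associated with the $(n-3)$-form $\Lambda u$ is $\lesssim F+\|D^{c*}v\|$. The case already treated gives $\|D^c\Lambda v\|\lesssim F+\|D^{c*}v\|$. Using the second commutator and (5.5), we obtain
$$2J\le F+\|D^*v\|\lesssim F+\|D^cv\|+\|D^{c*}v\|\lesssim F+\sqrt{FJ}.$$
So again $J\lesssim F$.

By (5.2) and (5.3), we now have
$$\|D'v\|+\|D''v\|+\|D'^*v\|+\Theta_f(v)^{1/2}\lesssim F. \tag{5.6}$$

**Step 2: descent through the Hodge types.** Put $\alpha=\partial f=-a\,\partial r/r$. By (5.4), (5.6) and $a\le b+1$,
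$$\|\iota_\alpha v\|+\|\iota_{\bar\alpha}v\|\lesssim F.$$
Since $D'^*=\partial^*+\iota_{\bar\alpha}$, it follows that $\|\partial^*v\|\lesssim F$.

Let $v_p$ be the component of $v$ whose total type has first index $p$. Different types are orthogonal. So each of the forms
$$\iota_\alpha v_p,\qquad\partial^*v_{p+1},\qquad\bar\partial v_{p+1}+\alpha\wedge v_p,\qquad\partial v_{p+1}+\bar\alpha\wedge v_{p+2}$$
has norm $\lesssim F$. The last two are components of $D''v$ and $D'v$.

Put $m_p=\big\||\alpha|\,v_p\big\|$, so that $m_p^2=\|\alpha\wedge v_p\|^2+\|\iota_\alpha v_p\|^2$. Applying (4.5) to $v_{p+1}$ gives
$$m_p\le\|\bar\partial v_{p+1}\|+CF\le\|\partial v_{p+1}\|+\|\partial^*v_{p+1}\|+CF\le m_{p+2}+C'F .$$
Only finitely many types occur, so $m_p\lesssim F$ for all $p$. Thus
$$a^2\int r^{-2}|dr|^2|v|^2\lesssim F^2.$$
By (5.4) and (5.6), we also have $a\int r^{-2}(1-|dr|^2)|v|^2\lesssim F^2$. Multiply this by $a\le b+1$ and add the two estimates to obtain (5.1). ∎

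Next we remove the support condition at $0$, by the weight iteration familiar from Agmon's decay estimates.

**Corollary 5.2.** *Let $k\le n-1$ and $b\ge0$. Let $u\in W(Y_R)$ be a $k$-form vanishing near $r=R$, with $r^bu,\ r^bdu,\ r^b\delta_bu\in L^2$. Then (5.1) holds for every positive $a\in[b,b+1]$. In particular, its left side is finite.*

*Proof.* Suppose $r^{a-1}u\in L^2$. Apply (5.1) to $\chi_\varepsilon u$, where $\chi_\varepsilon$ vanishes near $0$, equals $1$ for $r\ge\varepsilon$, and satisfies $|d\chi_\varepsilon|\le C/r$. Letting $\varepsilon\to0$ gives (5.1) for $u$. So it suffices to prove $r^{a-1}u\in L^2$. This holds for $a=b+1$.

Suppose it holds for some $a>b$. We may assume $C_b\ge1$. Put
$$\eta=\min\big(a-b,\ a/(4C_b)\big),\qquad g=(r+\varepsilon)^{-\eta}.$$
The function $g$ is bounded and Lipschitz, with $|dg|\le\eta g/r$. So (5.1) applies to $gu$ and gives
$$a\|r^{a-1}gu\|\le C_b\big(\|r^ag\,du\|+\|r^ag\,\delta_bu\|+2\eta\|r^{a-1}gu\|\big).$$
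Absorb the last term and let $\varepsilon\to0$. Since $r^ag\le r^b$, we get $r^{a-\eta-1}u\in L^2$.

Iterating, we reach $a=b$ if $b>0$, and arbitrarily small $a$ if $b=0$. ∎

## 6. Proof of Theorem 2.1

We use induction on $n$, for all $(X,Z,E)$ at once. The case $n=0$ is trivial. At points of $M$ the three properties follow from Lemma 2.2.

Fix $0\in Z$ and use the notation of §3. By Proposition 3.3(a), Lemma 2.2 and the induction hypothesis, **(S), (I) and (C) hold on $Y_R$**. For (I) we also use that Deligne's construction of $IC$ commutes with stratum-preserving homeomorphisms and with products by $I^2$.

We prove the three properties on $U_R$, for $E$ and $E^\vee$ simultaneously.

### 6.1. Property (S)

Let $u,v$ be as in (S). After a cut-off, both have compact support in $U_R$. Their degrees add up to $2n-1$. Exchanging $E$ and $E^\vee$ if necessary, we may assume that $\deg u\le n-1$.

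Decompose $u=u^0+u^1$ orthogonally in $L^2(U_R)$, with
$$\delta u^0=0,\qquad u^1\in\overline{dC_c^\infty(M\cap U_R)} . \tag{6.1}$$
Then $du^1=0$ and $\int u^1\wedge dv=0$, so $B(u^1,v)=0$.

Choose a compactly supported cut-off $\chi$ equal to $1$ near $\operatorname{supp}v$, and put $w=\chi u^0$. Then $B(u,v)=B(w,v)$, and $w,dw,\delta w\in L^2$. Corollary 5.2 with $b=0$ gives
$$\sup_{0<a\le1}\ a\|r^{a-1}w\|<\infty . \tag{6.2}$$

For fixed $a>0$, the forms $\chi_\varepsilon r^aw$ therefore converge to $r^aw$ in the graph norm of $d$. They have compact support in $Y_R$, where (S) holds. Hence $B(r^aw,v)=0$.

Now let $a\to0$. We have $r^aw\to w$ in $L^2$, and
$$d(r^aw)=r^adw+a\,r^{a-1}dr\wedge w .$$
The last term is bounded in $L^2$ by (6.2), and tends to $0$ on compact subsets of $Y_R$. So it tends weakly to $0$. Therefore $B(w,v)=0$, which proves (S) on $U_R$.

### 6.2. Property (I)

For $\rho\le R$, the cohomology of $\mathcal L^\bullet(Y_\rho,E)$ is $IH^*(Y_\rho,E)$. It is finite-dimensional, because $IC_X(E)$ is constructible and $Y_\rho$ is semianalytic and relatively compact. By the open mapping theorem for Fréchet spaces, **the exact forms are closed in $L^2_{\rm loc}(Y_\rho)$**.

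**Lemma 6.1.** *Let $k\le n-1$ and $u\in\mathcal L^k(Y_\rho,E)$, with $du$ square integrable near $0$. There is $\gamma\in\mathcal L^{k-1}(Y_\rho,E)$, vanishing near $r=\rho$, such that $u-d\gamma\in\mathcal L^k(U_\rho,E)$.*

*Proof.* It suffices to find $\gamma$ on a smaller punctured neighbourhood and then cut it off.

Apply (2.1) in the product structure of Proposition 3.3(b). The form $u_1=\pi^*Pu+K\,du$ differs from $u$ by an exact form. By the distortion bounds, its $L^2$ norm on $\{t_0\le t\le T\}$ grows at most exponentially in $T$. So, after shrinking $\rho$, we have $r^bu_1\in L^2(Y_\rho)$ for some integer $b\ge0$.

Suppose $b\ge1$. In the norm $\|r^b\cdot\|$, subtract from $u_1$ its orthogonal projection onto $\overline{dC_c^\infty(M\cap Y_\rho)}$. The result $u_2$ satisfies $du_2=du$ and $\delta_bu_2=0$. The difference $u_1-u_2$ is exact, since exact forms are closed in $L^2_{\rm loc}$.

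Apply Corollary 5.2 with $a=b$ to a cut-off of $u_2$. It shows that $r^{b-1}u_2$ is $L^2$ near $0$. Repeat this step until $b=0$. ∎

Let $j:Y_R\to U_R$ be the inclusion. Since the sheaves are fine, $j_*j^*\mathcal L^\bullet$ represents $Rj_*IC_{Y_R}(E)$. By Lemma 6.1, the map
$$H^k(\mathcal L^\bullet_0)\longrightarrow H^k\big((j_*j^*\mathcal L^\bullet)_0\big) \tag{6.3}$$
is bijective for $k\le n-1$. We now show that $H^k(\mathcal L^\bullet_0)=0$ for $k\ge n$.

**Degree $n$.** We show that every closed $w\in\mathcal L^n(U_\rho,E)$ is exact on $U_\rho$. By Lemma 6.1 it suffices to show that $w$ is exact on $Y_\rho$.

Suppose it is not. By Hahn–Banach there is an $E^\vee$-valued $L^2$ form $\varphi$ of degree $n$, compactly supported in $Y_\rho$, which annihilates all exact forms and has $\int w\wedge\varphi\neq0$. Testing against $dC_c^\infty$ shows that $d\varphi=0$.

In (2.1), choose $\sigma$ supported at values of $t$ smaller than those on $\operatorname{supp}\varphi$. Then $P\varphi=0$. So $\varphi=dK\varphi$, and $K\varphi$ vanishes near $r=\rho$. Lemma 6.1, applied to $K\varphi$, gives $\varphi=d\beta$ with $\beta\in\mathcal L^{n-1}(U_\rho,E^\vee)$ compactly supported in $U_\rho$. By §6.1, $\int w\wedge d\beta=0$, a contradiction.

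**Degrees $k\ge n+1$.** Here we use the argument of Donnelly–Fefferman and Gromov [DF, Gr]. On $U_\rho$ put
$$\phi=-\log(\rho^2-r^2),\qquad\omega'=i\partial\bar\partial\phi=\mu\,\omega+i\partial\phi\wedge\bar\partial\phi,\qquad\mu=\frac2{\rho^2-r^2}.$$
Then $|\partial\phi|_{\omega'}\le1$.

Since (S) holds on $U_\rho$, we may apply (4.4) and (4.5) for the metric $\omega'$, with $f=\tau\phi$ and $\tau>0$. For $k$-forms $v\in W_c(U_\rho)$ they give
$$\tau(k-n)\|v\|^2\le2\big(Q(v)^{1/2}+\tau\|v\|\big)^2 .$$
Taking $\tau=1/8$ yields $\|v\|^2\le64\,Q(v)$.

The metric $\omega'$ is complete on the ambient ball. So cut-offs extend this estimate to all $v$ with $v,dv,\delta v\in L^2(\omega')$. By the standard Hilbert space argument, every closed $k$-form in $L^2(\omega')$ has a primitive in $L^2(\omega')$.

It remains to compare norms. Relative to $\omega$, the form $\omega'$ has $n-1$ eigenvalues equal to $\mu$, and one eigenvalue $\mu'\in[\mu,C\mu^2]$. Consider a component of a $k$-form with $e\in\{0,1,2\}$ indices in the last complex direction. On passing from $\omega$ to $\omega'$, its density $|\cdot|^2\,d\mathrm{vol}$ is multiplied by
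$$(\mu'/\mu)^{1-e}\mu^{n-k}.$$
This factor is bounded when $k\ge n+1$. So a closed germ in $\mathcal L^k_0$ lies in $L^2(U_\rho,\omega')$ for small $\rho$, and is therefore exact.

The cohomology sheaves of $IC_{Y_R}(E)$ also vanish in degrees $\ge n$. Together with (6.3), this gives
$$\mathcal L^\bullet(E)|_{U_R}\simeq\tau_{\le n-1}Rj_*IC_{Y_R}(E)=IC_{U_R}(E).$$
The last equality is Deligne's formula [GM, §3]. This proves (I).

### 6.3. Property (C)

By (I), the exact forms are now closed in $L^2_{\rm loc}(U_R)$, and $d$ is open onto them. This has the following consequence.

$(*)$ *On any relatively compact open subset of $U_R$, a weakly null sequence of exact forms on $U_R$ has a weakly null sequence of primitives.*

Indeed, the primitives of least $L^2$ norm on that subset are bounded, by openness. Any weak limit point is a closed form orthogonal to all closed $L^2$ forms, so it is zero.

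Let $u_j,v_j$ be as in (C). By symmetry we may assume $k=\deg u_j\le n$. We use induction on $k$. Decompose $u_j=u_j^0+u_j^1$ as in (6.1). Both sequences are weakly null.

The forms $u_j^1$ are exact, and vanish if $k=0$. Take primitives $\gamma_j$ as in $(*)$ near the supports of the $v_j$. By (S) and the induction hypothesis,
$$\int u_j^1\wedge v_j=\pm\int\gamma_j\wedge dv_j\to0 .$$

It remains to show that $u_j^0\to0$ in $L^2_{\rm loc}(U_R)$. The forms $*u_j^0$ are closed and weakly null.

If $k\le n-1$, apply (C) on $Y_R$ to cut-offs of $u_j^0$ and $*u_j^0$. This gives $u_j^0\to0$ in $L^2_{\rm loc}(Y_R)$. Corollary 5.2 with $b=0$ and $a=1/2$ bounds $r^{-1/2}u_j^0$ in $L^2$ near $0$, uniformly in $j$. So $u_j^0\to0$ in $L^2_{\rm loc}(U_R)$.

If $k=n$, then $*u_j^0$ is exact by §6.2. Take primitives $\gamma_j'$ as in $(*)$. For any compactly supported cut-off $\chi$, property (S) and the case of degree $n-1$ give
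$$\int\chi|u_j^0|^2=\pm\int d(\chi u_j^0)\wedge\gamma_j'\to0 .$$

This proves (C) and completes the proof of Theorem 2.1. ∎

## 7. Proof of the main theorems

Theorem A is property (I).

Let $X$ be compact. The global sections of the fine complex $\mathcal L^\bullet(E)$ form the complex $d_{\max}$. This proves B(1).

Property (S) says that $d_{\max}\subset(\delta_{\max})^*=d_{\min}$, which is B(2). Taking adjoints gives $\delta_{\max}=\delta_{\min}$. Hence $\Delta$ is the self-adjoint operator associated with the form $Q$ on $W(X)$, and its kernel in degree $k$ is $\mathcal H^k$.

Suppose $u_j\to0$ weakly in the Hilbert space $W(X)$. Then $u_j$ and $*u_j$ are weakly null, so (C) gives $\|u_j\|^2\to0$. Thus $W(X)\to L^2$ is compact, and $\Delta$ has compact resolvent. The Hodge decomposition of the Hilbert complex then gives $\mathcal H^k\cong H^k_{(2)}(M,E)$. This proves B(3).

Finally, let $\omega$ be a Kähler metric on $X$. By Proposition 4.1, the operators $L$, $\Lambda$ and the type projections preserve $W(X)$. By (4.5), different types are $Q$-orthogonal. By (4.6), $Q(Lu,v)=Q(u,\Lambda v)$. Hence all these operators commute with $\Delta$ and preserve its kernel.

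The Hodge decomposition, the hard Lefschetz theorem and the Hodge–Riemann relations now follow from pointwise linear algebra, as on a compact Kähler manifold. This proves Theorem C. ∎
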